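\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[mathscr]{euscript}
\usepackage{enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\mb}[1]{\mathbb{#1}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\ms}[1]{\mathscr{#1}}
\DeclareMathOperator{\re}{Re}

\begin{document}
\title[Connectedness and Maximality]{Connectedness and Maximality for Noncommutative Hardy Algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the invertible operators in any nest algebra on a separable Hilbert space form a connected group. The decisive case is the algebra of triangular operators on $\ell^2(\mb{Z})$, which is the Hardy algebra of the shift correspondence over $\ell^\infty(\mb{Z})$. There, every invertible $A$ is a product of at most $c\,(1+\log\max\{\Vert A\Vert,\Vert A^{-1}\Vert\})$ exponentials of triangular contractions. The proof combines an analytic cutoff with the theorem of Marcus, Spielman, and Srivastava. The same cutoff answers a question asked by Arveson in 1967: every ultraweakly closed subdiagonal algebra is maximal.
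\end{abstract}

\maketitle

\section{Introduction}

We study two old questions about how closely a noncommutative Hardy algebra must resemble $H^\infty(\mb{D})$. The first comes from the classical fact that the invertible group of $H^\infty(\mb{D})$ is disconnected. Its identity component consists of the functions $e^h$ with $h \in H^\infty(\mb{D})$, while
\begin{equation}\label{classical}
f(z) = \left(\frac{1+z}{1-z}\right)^{i}
\end{equation}
is invertible and has no bounded logarithm.

Muhly and Solel associate a Hardy algebra $H^\infty(E)$ with each $W^*$-cor\-res\-pon\-dence $E$ over a $W^*$-algebra $M$ \cite{MS04}, and a weighted Hardy algebra $H^\infty(E,Z)$ with each suitable sequence of weights $Z$ \cite{MS16}. Commutant lifting and Nevanlinna-Pick interpolation hold in these algebras much as they do on the disc. This is shown in \cite{MS04} without weights and by Good \cite{Good} with weights; see \cite{Norton, BP} for related theorems. One of the simplest cases beyond the scalars is the shift correspondence over $M = \ell^\infty(\mb{Z})$. Its Hardy algebra is the algebra $\mc{T}(\mb{Z})$ of lower triangular operators on $\ell^2(\mb{Z})$, the setting of time-varying interpolation \cite{BGK}, and it contains $H^\infty(\mb{D})$ as the matrices that are constant along diagonals. It is natural to ask whether the obstruction exhibited by \eqref{classical} has a counterpart in $\mc{T}(\mb{Z})$.

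This is the central case of the \emph{connectedness problem} for nest algebras \cite{Davidson}. Pitts \cite{Pitts} showed that an operator which had been proposed as a counterexample in $\mc{T}(\mb{Z})$ lies in the identity component. Davidson and Orr \cite{DO} proved connectedness for nests of infinite multiplicity, and Davidson, Orr, and Pitts \cite{DOP} extended this to nests with no isolated atoms of finite multiplicity. Their methods need infinite multiplicity, and they do not reach $\mc{T}(\mb{N})$ or $\mc{T}(\mb{Z})$.

We solve the problem. The main estimate says that there is an absolute constant $c_0$ such that every invertible element $A$ of the triangular algebra over an interval of $\mb{Z}$, finite or infinite, can be written as
\begin{equation}\label{preview}
A = e^{x_1} \cdots e^{x_m}, \qquad m \leq c_0 \left(1 + \log \max\{\Vert A \Vert, \Vert A^{-1} \Vert\}\right),
\end{equation}
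where the $x_k$ are triangular contractions. The logarithm is clearly necessary. Combining \eqref{preview} with \cite{DOP}, we find that \emph{the invertible group of every nest algebra on a separable Hilbert space is connected}. We also find that the Hardy algebra of a permutation has a connected invertible group if and only if the permutation has no finite orbit.

The proof manufactures the multiplicity that the nest lacks. We split $A$ into $m$ triangular factors that are within about $1/m$ of being unitary. The off-diagonal part of each factor has columns of squared norm about $1/m^2$, and this lets us deform the factor to an operator that lives on a set of coordinates of density $1/(4m)$. All $m$ factors then fit side by side on a quarter of the coordinates. Repeating the process frees enough room for an Eilenberg swindle, the device used by Kuiper \cite{Kuiper} and in \cite{DO}. The deformation has two ingredients. One is the cutoff $(1+g)^{-1}$ with $\re g \geq 0$, a classical tool that appears in the noncommutative setting in, for instance, \cite{Rand}. The other is the theorem of Marcus, Spielman, and Srivastava \cite{MSS}, which Orr \cite{Orr} has applied to the ideals of nest algebras.

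The second question is Arveson's. The Hardy algebra of an automorphism is an analytic crossed product \cite{MMS}, and thus a subdiagonal algebra in the sense of \cite{Arveson}. Like $H^\infty(\mb{D})$, it contains every element of the ambient von Neumann algebra whose negative Fourier coefficients vanish. Arveson asked whether the corresponding property, called maximality, holds for \emph{every} ultraweakly closed subdiagonal algebra. Exel \cite{Exel} proved that it does in the finite tracial case. In the $\sigma$-finite case, Ji, Ohwada, and Saito \cite{JOS} showed that maximality implies invariance under the modular group, and Xu \cite{Xu} proved the converse. We use the same cutoff to prove maximality with no additional hypothesis. As far as we know, neither question has been answered before.

Section \ref{prelim} fixes notation. Section \ref{sampling} contains the cutoff lemma and a sampling theorem for triangular matrices. These yield the compression theorem, Theorem \ref{compression}, in Section \ref{compress}. Section \ref{connected} contains the main results, Theorems \ref{factorization} and \ref{nests}. Section \ref{maximal} answers Arveson's question in Theorem \ref{maximality}; it depends only on Lemma \ref{cutoff}.

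\section{Preliminaries}\label{prelim}

\subsection{Triangular Operators and Nest Algebras}

We write $1$ for identity operators, $\{e_s\}$ for the standard basis of $\ell^2(\mb{Z})$, and $p_S$ for the projection onto $\ell^2(S)$. A matrix $A$ is \emph{triangular} if $A_{ts} = 0$ for $t < s$, and \emph{strictly triangular} if its diagonal also vanishes. It is \emph{unipotent} if $A - 1$ is strictly triangular. For an interval $I \subseteq \mb{Z}$, $\mc{T}(I)$ is the algebra of bounded triangular operators on $\ell^2(I)$. Compression to a subinterval $J$ is a contractive unital homomorphism from $\mc{T}(I)$ to $\mc{T}(J)$.

A \emph{nest} $\mc{N}$ is a complete chain of projections containing $0$ and $1$. The \emph{nest algebra} $\mc{T}(\mc{N})$ consists of the operators that leave their ranges invariant. An \emph{interval} of $\mc{N}$ is a projection $N_+ - N_-$ with $N_- < N_+$ in $\mc{N}$, and an \emph{atom} is a minimal interval. Two orthogonal intervals are \emph{adjacent} if they have a common endpoint. Compression to an interval is multiplicative on $\mc{T}(\mc{N})$. We need the following special case of the theorem of Davidson, Orr, and Pitts, and we use it only in Theorem \ref{nests}.

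\begin{theorem}[\cite{DOP}]\label{DOPtheorem}
Let $\mc{K}$ be a nest on a separable Hilbert space in which no atom of finite rank is adjacent to another atom. Then the invertible group of $\mc{T}(\mc{K})$ is connected.
\end{theorem}

\subsection{The Hardy Algebra of a Permutation}\label{permutation}

Let $\alpha$ be a permutation of a set $\Omega$ and let $M = \ell^\infty(\Omega)$. Let $E_\alpha$ be $M$, viewed as a Hilbert module over itself, with left action $a \cdot \xi = (a \circ \alpha)\xi$. Inducing the diagonal representation of $M$ to the Fock space gives the Hilbert space $\ell^2(\Omega \times \mb{N}_0)$. On it, the left action and the creation operator $T$ of the vector $1 \in E_\alpha$ are
\begin{equation*}
\varphi_\infty(a) e_{s,n} = a(\alpha^n s) e_{s,n}, \qquad T e_{s,n} = e_{s,n+1}.
\end{equation*}
The Hardy algebra $H^\infty(E_\alpha)$ is the ultraweak closure of the finite sums $\sum_k \varphi_\infty(a_k) T^k$. By Fej\'er summation, it consists of the bounded operators that are reduced by each $\ell^2(\{s\} \times \mb{N}_0)$ and whose matrix there is triangular with $(n+k,n)$ entry $a_k(\alpha^{n+k}s)$, for some sequence $\{a_k\}$ in $M$.

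Consequently $H^\infty(E_\alpha)$ is the $\ell^\infty$-direct sum of the algebras belonging to the orbits of $\alpha$. If we identify an infinite orbit with $\mb{Z}$, the matrices just described are the compressions of a single triangular matrix to the intervals $[s,\infty)$. Thus the summand of an infinite orbit is isometrically isomorphic to $\mc{T}(\mb{Z})$.

\subsection{Exponential Length}

Let $\mc{A}$ be a unital operator algebra with invertible group $G(\mc{A})$. For $A \in G(\mc{A})$ put
\begin{equation*}
\kappa(A) = \max\{\Vert A \Vert, \Vert A^{-1} \Vert\}.
\end{equation*}
Let $\lambda(A)$ be the least $m \geq 0$ such that $A = e^{x_1} \cdots e^{x_m}$ with $x_k \in \mc{A}$ and $\Vert x_k \Vert \leq 1$, and let $\lambda(A) = \infty$ if there is no such $m$. Then $\lambda(A)$ is finite exactly when $A$ is in the identity component. Put $d(A,B) = \lambda(AB^{-1})$.

Most of our work is with finite matrices. For $S \subseteq \mb{Z}$, let $\mc{T}_0(S)$ consist of the triangular matrices $x = p_S x p_S$ on $\ell^2(\mb{Z})$ with finitely many nonzero entries. Let $\mc{G}(S)$ be the group of invertible matrices in $1 + \mc{T}_0(S)$. We define $\lambda_S$ on $\mc{G}(S)$ as above, with exponents from $\mc{T}_0(S)$. When $S = \mb{Z}$ we write simply $\mc{T}_0$, $\mc{G}$, and $\lambda$.

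\begin{lemma}\label{length}
The following hold in $\mc{G}$.
\begin{enumerate}[label=(\arabic*),ref=(\arabic*)]
\item \label{l1} The function $d$ is a right invariant metric, and $d(CA,CB) \leq \lceil \kappa(C)^2 \rceil \, d(A,B)$.
\item \label{l2} If $\Vert A - 1 \Vert \leq 1/2$, then $\lambda(A) \leq 1$. If $X \in \mc{T}_0$ and $X^2 = 0$, then $\lambda(1+X) \leq \lceil \Vert X \Vert \rceil$.
\item \label{l3} If $\{A_\theta\}_{0 \leq \theta \leq 1}$ is a path with Lipschitz constant $c$ and $\Vert A_\theta^{-1} \Vert \leq k$, then $d(A_0,A_1) \leq \lceil 2ck \rceil$.
\item \label{l4} If $A_j \in \mc{G}(S_j)$ for finitely many disjoint sets $S_j$, then the $A_j$ commute, $\kappa(\prod_j A_j) = \max_j \kappa(A_j)$, and $\lambda(\prod_j A_j) \leq \max_j \lambda_{S_j}(A_j)$.
\item \label{l5} If $J$ is an interval, then $A \mapsto p_J A p_J + 1 - p_J$ is a homomorphism from $\mc{G}$ to $\mc{G}(J)$ that increases neither $\kappa$ nor $\lambda$.
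\end{enumerate}
\end{lemma}

\begin{proof}
Part \ref{l1} follows from $Ce^xC^{-1} = e^{CxC^{-1}}$, and part \ref{l2} from the power series of the logarithm. For part \ref{l3}, divide $[0,1]$ into $\lceil 2ck \rceil$ equal parts and use part \ref{l2}. For part \ref{l4}, pad the factorizations with zero exponents and add the exponents that occupy the same position. Part \ref{l5} holds because compression to $J$ is a contractive homomorphism.
\end{proof}

\section{A Sampling Theorem for Triangular Matrices}\label{sampling}

The goal of this section is to show that a triangular matrix with short columns can be approximately factored, within the triangular algebra, through a sparse set of coordinates. We begin with the cutoff.

\begin{lemma}\label{cutoff}
Let $y$, $g$, and $N$ be bounded operators on a Hilbert space.
\begin{enumerate}[label=(\arabic*),ref=(\arabic*)]
\item \label{c1} If $\re y \geq c > 0$, then $y^{-1}$ lies in the closed unital algebra generated by $y$, $\Vert y^{-1} \Vert \leq 1/c$, and $\re (y^{-1}) \leq (\re y)^{-1}$.
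\item \label{c2} If $\re g \geq \gamma N^*N$ with $\gamma > 0$, then $b = (1+g)^{-1}$ satisfies
\begin{equation*}
\Vert b \Vert \leq 1, \qquad \Vert 1 - b \Vert \leq 1, \qquad \Vert Nb \Vert \leq \frac{1}{2\sqrt{\gamma}}.
\end{equation*}
\end{enumerate}
\end{lemma}

\begin{proof}
For small $t > 0$ we have $\Vert 1 - ty \Vert < 1$, so $y^{-1}$ is given by a Neumann series. The norm bound follows from $\Vert y\xi \Vert \geq c\Vert \xi \Vert$. If $y = H + iK$ with $H$ and $K$ self-adjoint, then
\begin{equation*}
\re(y^{-1}) = (y^*H^{-1}y)^{-1} = (H + KH^{-1}K)^{-1} \leq H^{-1}.
\end{equation*}
For part \ref{c2}, let $\eta = b\xi$, so that $g\eta = (1-b)\xi$. Then
\begin{equation*}
\Vert \xi \Vert^2 = \Vert \eta \Vert^2 + 2\re\langle \eta, g\eta \rangle + \Vert g\eta \Vert^2 \geq 4 \re\langle \eta, g\eta \rangle \geq 4\gamma \Vert N\eta \Vert^2,
\end{equation*}
and all three estimates follow.
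\end{proof}

\begin{theorem}[\cite{MSS}, Theorem 1.4]\label{MSStheorem}
Let $v_1, \ldots, v_n$ be independent random vectors in a finite dimensional Hilbert space, each taking finitely many values. If $\sum_k \mb{E}\, v_k v_k^* = 1$ and $\mb{E} \Vert v_k \Vert^2 \leq \varepsilon$ for all $k$, then $\Vert \sum_k v_k v_k^* \Vert \leq (1 + \sqrt{\varepsilon})^2$ with positive probability.
\end{theorem}

An \emph{$L$-block} is an interval $[aL, (a+1)L) \cap \mb{Z}$ with $a \in \mb{Z}$. An \emph{$L$-selector} is a subset of $\mb{Z}$ with exactly one point in each $L$-block. The next lemma uses the repeated halving of Nitzan, Olevskii, and Ulanovskii \cite{NOU}. Statements of this kind for selectors are due to Bownik \cite{Bownik}; we derive the one we need from Theorem \ref{MSStheorem}.

\begin{lemma}\label{selector}
Let $\{w_s\}_{s \in \mb{Z}}$ be vectors, finitely many of them nonzero, such that $\Vert w_s \Vert \leq \delta$ and $W = \sum_s w_s w_s^*$ has norm at most $10$. Let $L$ be a power of $2$ with $100\,\delta\sqrt{L} \leq 1$. Then there is an $L$-selector $\sigma$ such that
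\begin{equation*}
\Big\Vert L \sum_{s \in \sigma} w_s w_s^* - W \Big\Vert \leq 100\,\delta\sqrt{L}.
\end{equation*}
\end{lemma}

\begin{proof}
We work in the span of the vectors. First consider finitely many pairs $(w,w')$ of vectors of norm at most $\rho$, where $0 < \rho \leq 1$, such that $\sum (ww^* + w'w'^*) \leq 1$. For each pair let $u = (w+w')/\sqrt{2}$ and $v = (w-w')/\sqrt{2}$. Then
\begin{equation*}
uu^* + vv^* = ww^* + w'w'^*, \qquad uv^* + vu^* = ww^* - w'w'^*.
\end{equation*}
Choose an independent uniform sign $\epsilon$ for each pair and put $z = u \oplus \epsilon v$. We have $\Vert z \Vert^2 \leq 2\rho^2$ and $\sum \mb{E}\, zz^* = (\sum uu^*) \oplus (\sum vv^*) \leq 1$. Adjoin deterministic vectors of squared norm at most $2\rho^2$ so that the expectations add up to $1$. Theorem \ref{MSStheorem} then gives signs for which
\begin{equation*}
\left\Vert \begin{bmatrix} 1 & V \\ V^* & 1 \end{bmatrix} \right\Vert \leq (1 + \sqrt{2}\rho)^2, \qquad \text{where } V = \sum \epsilon\, uv^*.
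\end{equation*}
The left side is $1 + \Vert V \Vert$, so $\Vert V \Vert \leq 5\rho$. Select $w$ when $\epsilon = 1$ and $w'$ when $\epsilon = -1$. Twice the sum of the rank one operators of the selected vectors differs from the full sum by $V + V^*$, which has norm at most $10\rho$. By rescaling, if the full sum is at most $16$ and the vectors have norm at most $\rho \leq 4$, the difference can be made at most $40\rho$.

Now let $\sigma_0 = \mb{Z}$. Given a $2^k$-selector $\sigma_k$ with $2^k < L$, put $W_k = 2^k \sum_{s \in \sigma_k} w_s w_s^*$, and pair the two points of $\sigma_k$ in each $2^{k+1}$-block. As long as $\Vert W_k \Vert \leq 16$, we may apply the preceding paragraph to the vectors $2^{k/2} w_s$, selecting arbitrarily from pairs of zero vectors. This gives a $2^{k+1}$-selector $\sigma_{k+1}$ with $\Vert W_{k+1} - W_k \Vert \leq 40 \cdot 2^{k/2}\delta$. The errors add up to at most $40\,\delta\sqrt{L}/(\sqrt{2}-1) \leq 100\,\delta\sqrt{L} \leq 1$. Hence $\Vert W_k \Vert \leq 11$ throughout, and the last selector has the required property.
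\end{proof}

\begin{theorem}[Triangular Sampling]\label{samplingtheorem}
Let $N \in \mc{T}_0$ be strictly triangular, with $\Vert N \Vert \leq 3$ and $\Vert Ne_s \Vert \leq \delta$ for all $s$. Let $L \geq 2^{12}$ be a power of $2$ with $\delta\sqrt{L} \leq 10^{-6}$. Then there are an $L$-selector $\sigma$ and matrices $X, Y \in \mc{T}_0$ such that, with $p = p_\sigma$ and $q = 1 - p$,
\begin{enumerate}[label=(\arabic*)]
\item $X$ is strictly triangular, $X = Xp$, and $Y = pYq$;
\item $\Vert X \Vert \leq 4$ and $\Vert Y \Vert \leq 2$; and
\item $\Vert N - XY \Vert \leq 1/4$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $g \in \mc{T}_0$ be the diagonal of $16N^*N$ plus twice the part of $16N^*N$ below the diagonal. Then $\re g = 16N^*N$. We make no claim about $\Vert g \Vert$, but the rows of $g$ are short:
\begin{equation*}
\Vert g^* e_s \Vert \leq 32 \Vert N^*N e_s \Vert \leq 96\,\delta.
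\end{equation*}
Put $h = 1 - (1+g)^{-1} = g(1+g)^{-1} \in \mc{T}_0$. By Lemma \ref{cutoff},
\begin{equation*}
\Vert h \Vert \leq 1, \qquad \Vert N - Nh \Vert \leq \tfrac18, \qquad \Vert h^* e_s \Vert = \Vert (1+g^*)^{-1} g^* e_s \Vert \leq 96\,\delta.
\end{equation*}
The vectors $w_s = Ne_s \oplus h^*e_s$ have norm at most $97\,\delta$, and
\begin{equation*}
\sum_s w_s w_s^* = \begin{bmatrix} NN^* & Nh \\ h^*N^* & h^*h \end{bmatrix}
\end{equation*}
has norm at most $10$. By Lemma \ref{selector} there is an $L$-selector $\sigma$ for which this matrix is within $1/100$ of
\begin{equation*}
\begin{bmatrix} XX^* & XY_0 \\ Y_0^*X^* & Y_0^*Y_0 \end{bmatrix}, \qquad \text{where } X = \sqrt{L}\, Np \text{ and } Y_0 = \sqrt{L}\, ph.
\end{equation*}
Comparing entries gives $\Vert X \Vert \leq 4$, $\Vert Y_0 \Vert \leq 2$, and $\Vert N - XY_0 \Vert \leq 1/8 + 1/100$. In particular, $\Vert Np \Vert \leq 4/\sqrt{L} \leq 1/16$. Let $Y = Y_0 q$. Then $N - XY = Np + (N - XY_0)q$ has norm at most $1/4$.
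\end{proof}

\section{Compression to a Sparse Set}\label{compress}

We now show that an element of $\mc{G}$ with $\kappa \leq 33$ lies at bounded distance from one that satisfies the same bound and occupies only a quarter of the coordinates. The first lemma produces matrices to which the sampling theorem applies.

\begin{lemma}\label{splitting}\hfill
\begin{enumerate}[label=(\arabic*),ref=(\arabic*)]
\item \label{s1} If $A \in \mc{G}$ and $m \in \mb{N}$, then $A = B_m \cdots B_1$ with $B_k \in \mc{G}$ and $\kappa(B_k) \leq \kappa(A)^{1/m}$.
\item \label{s2} Let $B \in \mc{G}$ satisfy $\kappa(B) \leq 1 + \varepsilon \leq 4/3$. Then there is a unipotent $U = 1 + N \in \mc{G}$ with $d(B,U) \leq 4$, $\kappa(U) \leq 2$, and $\Vert Ne_s \Vert \leq 3\varepsilon$ for all $s$.
\end{enumerate}
\end{lemma}

\begin{proof}
\ref{s1}: By Cholesky factorization, choose $A_k \in \mc{G}$ with $A_k^*A_k = |A|^{2k/m}$, taking $A_0 = 1$ and $A_m = A$. Then $A_k = V_k |A|^{k/m}$ with $V_k$ unitary. The matrices $B_k = A_k A_{k-1}^{-1} = V_k |A|^{1/m} V_{k-1}^*$ have the required properties.

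\ref{s2}: Let $D$ be the diagonal of $B$ and put $U = D^{-1}B$. Since $D^{-1}$ is the diagonal of $B^{-1}$, we have $\kappa(D) \leq 4/3$. Hence $\kappa(U) \leq 2$, and $D$ has a diagonal logarithm of norm less than $4$, so $d(B,U) \leq 4$. The singular value decomposition shows that
\begin{equation*}
\Vert B - (B^{-1})^* \Vert \leq (1+\varepsilon) - (1+\varepsilon)^{-1} \leq 2\varepsilon.
\end{equation*}
The part of $B - (B^{-1})^*$ below the diagonal is $B - D$. Thus the columns of $B - D$ have norm at most $2\varepsilon$, and those of $N = D^{-1}(B-D)$ have norm at most $3\varepsilon$.
\end{proof}

The second lemma moves a unipotent matrix to nearby coordinates.

\begin{lemma}\label{moving}
Let $C = 1 + N \in \mc{G}(S)$ be unipotent. Let $\psi: S \to \mb{Z}$ be an injection such that
\begin{enumerate}[label=(\roman*),ref=(\roman*)]
\item \label{m1} for each $s \in S$, either $\psi(s) = s$ or $\psi(s) \notin S$; and
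\item \label{m2} $\max\{s, \psi(s)\} < \min\{t, \psi(t)\}$ whenever $N_{ts} \neq 0$.
\end{enumerate}
Let $\psi_*C = 1 + \sum_{s,t \in S} N_{ts}\, e_{\psi(t)} e_{\psi(s)}^*$. Then $\psi_*C$ is a unipotent element of $\mc{G}(\psi(S))$, $\kappa(\psi_*C) = \kappa(C)$, and $d(C, \psi_*C) \leq \lceil 4\pi\kappa(C)^2 \rceil$.
\end{lemma}

\begin{proof}
For $0 \leq \theta \leq 1$ define $V_\theta: \ell^2(S) \to \ell^2(\mb{Z})$ by $V_\theta e_s = e_s$ if $\psi(s) = s$, and otherwise by
\begin{equation*}
V_\theta e_s = \cos(\pi\theta/2)\, e_s + \sin(\pi\theta/2)\, e_{\psi(s)}.
\end{equation*}
By \ref{m1} the sets $\{s,\psi(s)\}$ are disjoint, so $V_\theta$ is an isometry. By \ref{m2} the matrix $C_\theta = 1 + V_\theta N V_\theta^*$ is unipotent. It is a copy of $C|_{\ell^2(S)}$ on the range of $V_\theta$ and the identity on the complement, so $\kappa(C_\theta) = \kappa(C)$. This path joins $C$ to $\psi_*C$ and has Lipschitz constant at most $\pi\Vert N \Vert \leq 2\pi\kappa(C)$. Apply Lemma \ref{length}\ref{l3}.
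\end{proof}

\begin{theorem}[Compression]\label{compression}
There is an absolute constant $c_1$ with the following property. If $J \subseteq \mb{Z}$ is an interval, $A \in \mc{G}(J)$, and $\kappa(A) \leq 33$, then there is a unipotent $A' \in \mc{G}(J \cap 4\mb{Z})$ such that
\begin{equation*}
\kappa(A') \leq 33 \qquad \text{and} \qquad d(A,A') \leq c_1.
\end{equation*}
\end{theorem}

\begin{proof}
By Lemma \ref{length}\ref{l5} we may take $J = \mb{Z}$. Put $m = 2^{50}$ and $L = 4m$. Then $33^{1/m} \leq 1 + 4/m$, and $\delta = 12/m$ satisfies $\delta\sqrt{L} = 24/\sqrt{m} \leq 10^{-6}$. Write $A = B_m \cdots B_1$ as in Lemma \ref{splitting}\ref{s1}.

Fix $k$, and let $U = 1 + N$ be the matrix that Lemma \ref{splitting}\ref{s2} associates with $B_k$. Since $\Vert N \Vert \leq 3$ and $\Vert Ne_s \Vert \leq \delta$, Theorem \ref{samplingtheorem} provides $\sigma$, $p$, $q$, $X$, and $Y$. Put $U_1 = 1 + XY$. Then $\Vert U_1U^{-1} - 1 \Vert \leq 1/2$, so
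\begin{equation}\label{step1}
d(U, U_1) \leq 1 \qquad \text{and} \qquad \Vert U_1^{-1} \Vert \leq 4.
\end{equation}
Next reverse the factors. The matrix $C = 1 + YX$ is a unipotent element of $\mc{G}(\sigma)$ with inverse $1 - YU_1^{-1}X$. Therefore
\begin{equation}\label{thirtythree}
\kappa(C) \leq 1 + 2 \cdot 4 \cdot 4 = 33.
\end{equation}
To compare $U_1$ with $C$, let $X' = qX$ and $U_2 = 1 + X'Y$. Because $X' = qX'p$ and $Y = pYq$, the matrices $X'$, $Y$, and $pXY$ have square zero, and $YX' = YX$. Multiplying out gives
\begin{gather}
\label{step2}
U_1 = U_2 (1 + pXY), \\
\label{step3}
(1+X')\, U_2\, (1-Y) = 1 + X' - Y = (1-Y)\, C\, (1+X').
\end{gather}
For each factor in these identities, $\kappa$ is bounded by an absolute constant. Hence \eqref{step1}, \eqref{step2}, and \eqref{step3}, together with parts \ref{l1} and \ref{l2} of Lemma \ref{length}, bound $d(B_k,C)$ by an absolute constant.

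Let $\psi$ send each $s \in \sigma$ to the point of $L\mb{Z} + 4(k-1)$ in the same $L$-block. Since $\sigma$ is an $L$-selector, Lemma \ref{moving} applies. By \eqref{thirtythree}, we obtain a unipotent $C_k = \psi_*C \in \mc{G}(L\mb{Z} + 4(k-1))$ with $\kappa(C_k) \leq 33$ and with $d(B_k,C_k)$ bounded by an absolute constant.

Finally, put $A' = C_m \cdots C_1$. The $m$ sets $L\mb{Z} + 4(k-1)$ are disjoint subsets of $4\mb{Z}$. Thus $A' \in \mc{G}(4\mb{Z})$, and $\kappa(A') \leq 33$ by Lemma \ref{length}\ref{l4}. Replace the factors of $A$ one at a time, starting from the right. Since $\kappa(B_m \cdots B_{k+1}) \leq 33$, Lemma \ref{length}\ref{l1} gives
\begin{equation*}
d(A,A') \leq 33^2 \sum_{k=1}^m d(B_k,C_k),
\end{equation*}
and the right side is bounded by an absolute constant.
\end{proof}

\section{Connectedness of the Invertible Group}\label{connected}

Applying Theorem \ref{compression} repeatedly to an $n \times n$ matrix would give only a bound of order $\log n$. However, the successive deformations need geometrically decreasing proportions of the coordinates. We can therefore place them on disjoint sets and carry them out simultaneously.

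\begin{theorem}[Uniform Factorization]\label{factorization}
There is an absolute constant $c_0$ such that for every interval $I \subseteq \mb{Z}$ and every $A \in G(\mc{T}(I))$,
\begin{equation*}
\log \kappa(A) \leq \lambda(A) \leq c_0 (1 + \log \kappa(A)).
\end{equation*}
In particular, $G(\mc{T}(\mb{N}))$ and $G(\mc{T}(\mb{Z}))$ are connected.
\end{theorem}

\begin{proof}
The lower bound follows from $\kappa(e^x) \leq e^{\Vert x \Vert}$. For the upper bound, suppose first that $A \in \mc{G}$ and $\kappa(A) \leq 33$. After a translation, $A \in \mc{G}([0,n))$ for some $n$. Let $A_0 = A$. Identifying $4^j\mb{Z}$ with $\mb{Z}$ and applying Theorem \ref{compression} inductively, we obtain unipotent matrices $A_j \in \mc{G}(4^j\mb{Z} \cap [0,n))$, $j \geq 1$, such that
\begin{equation}\label{chain}
\kappa(A_j) \leq 33 \qquad \text{and} \qquad \lambda_{4^j\mb{Z}}\left(A_j A_{j+1}^{-1}\right) \leq c_1, \qquad j \geq 0.
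\end{equation}
Once $j \geq 1$ and $4^j \geq n$, the set $4^j\mb{Z} \cap [0,n)$ is a single point and $A_j = 1$. Thus the products below are finite.

Write $B^{[r]}$ for the translate of a matrix $B$ by $r$ along the diagonal. The sets
\begin{equation*}
S_j = 4^j\mb{Z} + 4^{j-1} \qquad \text{and} \qquad S_j' = 4^j\mb{Z} + 2 \cdot 4^{j-1}, \qquad j \geq 1,
\end{equation*}
are pairwise disjoint. Define
\begin{align*}
P &= \prod_{j \geq 1} A_j^{[4^{j-1}]}, & F &= \prod_{j \geq 1} A_{j+1}^{[4^{j-1}]}, \\
F' &= \prod_{j \geq 1} A_{j+1}^{[2 \cdot 4^{j}]}, & F'' &= \prod_{j \geq 1} A_{j+1}^{[4^{j}]}.
\end{align*}
The $j^{th}$ factors of $P$ and $F$ lie in $\mc{G}(S_j)$, that of $F'$ lies in $\mc{G}(S'_{j+1})$, and that of $F''$ lies in $\mc{G}(S_{j+1})$. By \eqref{chain} and Lemma \ref{length}\ref{l4}, all four matrices have $\kappa \leq 33$, and
\begin{equation*}
d(P,F) = \lambda \Big( \prod_{j \geq 1} \left(A_j A_{j+1}^{-1}\right)^{[4^{j-1}]} \Big) \leq c_1.
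\end{equation*}

Put $c_2 = \lceil 4\pi \cdot 33^2 \rceil$. We have $F' = \psi_*F$ for the map
\begin{equation*}
\psi(4^{j+1}a + 4^{j-1}) = 4^{j+1}a + 2 \cdot 4^j, \qquad j \geq 1, \ a \in \mb{Z}.
\end{equation*}
Its domain lies in $\bigcup_j S_j$ and its range in $\bigcup_j S_j'$, so condition \ref{m1} of Lemma \ref{moving} holds. A nonzero off-diagonal entry of $F$ joins two points that have the same $j$ and lie in different $4^{j+1}$-blocks, and $\psi$ keeps each of these points in its block. So condition \ref{m2} holds, and $d(F,F') \leq c_2$. The same argument, with $4^j$ in place of $4^{j-1}$ in the domain of $\psi$, gives $d(F'',F') \leq c_2$. Since $P = A_1^{[1]}F''$,
\begin{equation*}
\lambda\big(A_1^{[1]}\big) = d(P,F'') \leq c_1 + 2c_2.
\end{equation*}
Lemma \ref{moving} also gives $d(A_1, A_1^{[1]}) \leq c_2$, and $d(A,A_1) \leq c_1$. Therefore $\lambda(A) \leq 2c_1 + 3c_2 =: c_0$.

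By Lemma \ref{splitting}\ref{s1}, an arbitrary $A \in \mc{G}$ is a product of at most $1 + \log \kappa(A)$ factors with $\kappa \leq 33$. Hence $\lambda(A) \leq c_0(1 + \log\kappa(A))$. Compressing the exponents to $I$ proves the theorem for finite intervals.

Now let $I$ be infinite, and let $m$ be the integer part of $c_0(1 + \log\kappa(A))$. Choose finite intervals $I_n$ increasing to $I$. The compression of $A$ to $I_n$ equals $e^{x_{n,1}} \cdots e^{x_{n,m}}$ for some contractions $x_{n,k} \in \mc{T}(I_n)$. Along a subsequence, each $x_{n,k}$ converges entrywise to a contraction $x_k \in \mc{T}(I)$. Compression to a finite interval $J$ is a homomorphism, so $A$ and $e^{x_1} \cdots e^{x_m}$ have the same compression to every such $J$. Thus they are equal.
\end{proof}

Because the bound does not depend on the interval, we can treat all strings of finite rank atoms in a nest at once.

\begin{theorem}[Connectedness]\label{nests}
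If $\mc{N}$ is any nest on a separable Hilbert space, then $G(\mc{T}(\mc{N}))$ is connected.
\end{theorem}

\begin{proof}
Call two atoms of finite rank equivalent if some interval of finite rank contains both. Each equivalence class is ordered like an interval of $\mb{Z}$, and its sum is an interval of $\mc{N}$, which we call a \emph{run}. A \emph{piece} is either a run or an atom of infinite rank. The pieces are mutually orthogonal, every atom lies in a piece, and two adjacent pieces cannot both have finite rank. Whenever a piece of finite rank has an adjacent piece, attach it to one such neighbor. This produces a family $\mc{Q}$ of mutually orthogonal intervals, each the sum of at most three consecutive pieces.

Let $\mc{K}$ be the nest obtained from $\mc{N}$ by deleting the projections that lie strictly between the endpoints of some $Q \in \mc{Q}$. The atoms of $\mc{K}$ are exactly the members of $\mc{Q}$, and none of finite rank is adjacent to another. By Theorem \ref{DOPtheorem}, $G(\mc{T}(\mc{K}))$ is connected. Moreover, $\mc{T}(\mc{N})$ consists of those $B \in \mc{T}(\mc{K})$ for which every $QBQ$, $Q \in \mc{Q}$, belongs to $\mc{T}(\mc{N})$. Indeed, if $N \in \mc{N}$ lies between the endpoints of $Q$, then $(1-N)BN = (1-N)QBQN$. The formula
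\begin{equation*}
\Delta(B) = \sum_{Q \in \mc{Q}} QBQ + \Big(1 - \sum_{Q \in \mc{Q}} Q\Big)
\end{equation*}
defines a continuous homomorphism of $G(\mc{T}(\mc{K}))$ into itself.

Let $A \in G(\mc{T}(\mc{N}))$, and choose a path $B_\theta$ from $A$ to $1$ in $G(\mc{T}(\mc{K}))$. The operator $\Delta(B_\theta)^{-1}B_\theta$ and its inverse compress to the identity on each $Q$, so both belong to $\mc{T}(\mc{N})$. Thus $\Delta(A)^{-1}A$ is in the identity component of $G(\mc{T}(\mc{N}))$.

It remains to treat $\Delta(A)$. It suffices to bound $\lambda(QAQ)$, computed in $Q\mc{T}(\mc{N})Q$, in terms of $\kappa(A)$ alone, for then we may take direct sums of the exponents. Write $QAQ = D(1+X)$, where $D$ is the block diagonal part with respect to the pieces of $Q$. Then $X^3 = 0$ and $\Vert X \Vert \leq 1 + \kappa(A)^2$, and $1 + X = \exp(X - X^2/2)$. So we need only consider the compression $A_R$ of $A$ to a single piece $R$.

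If $R$ is an atom, the polar decomposition gives $\lambda(A_R) \leq 4 + \lceil \log \kappa(A) \rceil$. If $R$ is a run, choose orthonormal bases of its atoms and index their union by an interval $I \subseteq \mb{Z}$, so that $R\mc{T}(\mc{N})R$ is a block triangular algebra with finite blocks that contains $\mc{T}(I)$. There is a block diagonal unitary $V$ such that the diagonal blocks of $V^*A_R$ are triangular. Then $V^*A_R \in G(\mc{T}(I))$, and Theorem \ref{factorization} gives $\lambda(A_R) \leq 4 + c_0(1 + \log\kappa(A))$.
\end{proof}

Matrix algebras over a nest algebra are again nest algebras, so the topological $K_1$-group of $\mc{T}(\mc{N})$ vanishes. For the Hardy algebras of Section \ref{permutation}, periodicity turns out to be the only obstruction to connectedness.

\begin{corollary}\label{hardy}
The group $G(H^\infty(E_\alpha))$ is connected if and only if the permutation $\alpha$ has no finite orbit.
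\end{corollary}

\begin{proof}
If every orbit is infinite, then $H^\infty(E_\alpha)$ is an $\ell^\infty$-direct sum of copies of $\mc{T}(\mb{Z})$, and the uniform bound of Theorem \ref{factorization} applies.

Suppose $s$ has an orbit of length $r$. On $\ell^2(\{s\} \times \mb{N}_0)$, each element of $H^\infty(E_\alpha)$ is a triangular block Toeplitz matrix with $r \times r$ blocks. Taking symbols gives a continuous unital homomorphism $\pi: H^\infty(E_\alpha) \to M_r(H^\infty(\mb{D}))$. With $f$ as in \eqref{classical}, the operator $f(T^r)$ is invertible in $H^\infty(E_\alpha)$, and $\det \pi(f(T^r)) = f^r$ has no bounded logarithm. Hence $f(T^r)$ is not in the identity component.
\end{proof}

\begin{remark}
In the notation of \cite{Good}, suppose that the products $Z^{(k)}$ of the weights and their inverses are uniformly bounded. Then the diagonal operator with entries $Z^{(k)}$ implements a similarity between $H^\infty(E_\alpha)$ and $H^\infty(E_\alpha,Z)$, so Corollary \ref{hardy} holds for the weighted algebra. We have not settled the case of general weights, such as those of the Dirichlet space. There the norm on an infinite orbit is a supremum over infinitely many differently weighted representations, and our method would need one selector that serves for all of them.
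\end{remark}

\section{Maximality of Subdiagonal Algebras}\label{maximal}

Let $\mc{M}$ be an arbitrary von Neumann algebra, and let $\Phi$ be a faithful normal conditional expectation of $\mc{M}$ onto a unital von Neumann subalgebra $\mc{D}$. Following \cite{Arveson}, a subalgebra $\mc{A} \subseteq \mc{M}$ is \emph{subdiagonal} with respect to $\Phi$ if $\mc{A} \cap \mc{A}^* = \mc{D}$, $\Phi$ is multiplicative on $\mc{A}$, and $\mc{A} + \mc{A}^*$ is ultraweakly dense in $\mc{M}$. It is \emph{maximal} if no larger algebra is subdiagonal with respect to $\Phi$. Throughout this section $\mc{A}$ is an ultraweakly closed subdiagonal algebra and $\mc{A}_0 = \mc{A} \cap \ker\Phi$.

In the proof of Theorem \ref{samplingtheorem}, the operator $g$ came from triangular truncation. The next lemma is the substitute here. Its proof adapts the Krein-Smulian argument of Hoffman and Rossi \cite{HR}, which Blecher, Flores, and Zimmer \cite{BFZ} carried over to operator algebras.

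\begin{lemma}\label{majorant}
For every self-adjoint $u \in \mc{M}$ and every $\varepsilon > 0$ there is $g \in \mc{A}$ with $\re g \geq u$ and $\Phi(g) = \Phi(u) + \varepsilon$.
\end{lemma}

\begin{proof}
Let $\ms{C}$ be the convex cone of self-adjoint $u \in \mc{M}$ such that for every $\varepsilon > 0$ some $a \in \mc{A}_0$ satisfies $\re a \geq u - \varepsilon$. We claim that $\ms{C}$ is ultraweakly closed. By the Krein-Smulian theorem and convexity, it suffices to show that $u \in \ms{C}$ whenever $u$ is the $\sigma$-strong limit of a net of contractions $u_\iota \in \ms{C}$.

Fix $0 < t \leq 1/4$. Put $v_\iota = u_\iota - t$ and $v = u - t$, and choose $a_\iota \in \mc{A}_0$ with $\re a_\iota \geq v_\iota$. Then $\re(1 + ta_\iota) \geq 1 + tv_\iota \geq 1/2$. By Lemma \ref{cutoff}\ref{c1} and the multiplicativity of $\Phi$, the operator $b_\iota = (1 + ta_\iota)^{-1}$ lies in $\mc{A}$ and satisfies
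\begin{equation*}
\Vert b_\iota \Vert \leq 2, \qquad \Phi(b_\iota) = 1, \qquad \re b_\iota \leq (1 + tv_\iota)^{-1}.
\end{equation*}
Let $b \in \mc{A}$ be an ultraweak cluster point of $\{b_\iota\}$. Since $(1+tv_\iota)^{-1}$ converges $\sigma$-strongly to $(1+tv)^{-1}$, we have $\Phi(b) = 1$ and $\re b \leq (1+tv)^{-1}$. Thus $a = (1-b)/t$ belongs to $\mc{A}_0$, and
\begin{equation*}
\re a \geq v(1+tv)^{-1} \geq v - 2tv^2 \geq u - 5t.
\end{equation*}
As $t$ is arbitrary, $u \in \ms{C}$, which proves the claim.

Let $\omega$ be a normal self-adjoint functional with $\omega \leq 0$ on $\ms{C}$. The cone contains the real vector space $\{\re a \mid a \in \mc{A}_0\}$, so $\omega$ vanishes on $\mc{A}_0 + \mc{A}_0^*$. Hence $\omega = \omega \circ \Phi$ on $\mc{A} + \mc{A}^*$, and by density on $\mc{M}$. The Hahn-Banach theorem now shows that $u - \Phi(u) \in \ms{C}$ for every self-adjoint $u$. Choose $a \in \mc{A}_0$ with $\re a \geq u - \Phi(u) - \varepsilon$, and put $g = a + \Phi(u) + \varepsilon$.
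\end{proof}

\begin{theorem}[Automatic Maximality]\label{maximality}
Every ultraweakly closed subdiagonal algebra $\mc{A}$ satisfies
\begin{equation*}
\mc{A} = \{x \in \mc{M} \mid \Phi(ax) = 0 \text{ for all } a \in \mc{A}_0\}.
\end{equation*}
In particular, $\mc{A}$ is maximal.
\end{theorem}

\begin{proof}
The right side contains every subdiagonal algebra that contains $\mc{A}$, because $\Phi$ is multiplicative on such an algebra. It therefore suffices to show that each $x$ on the right side belongs to $\mc{A}$.

Let $\omega$ be a normal positive functional with $\omega = \omega \circ \Phi$, and let $n \in \mb{N}$. In the GNS space of $\omega$, the images of $\mc{A}$ and $\mc{A}_0^*$ are orthogonal and have dense sum, and $x$ is orthogonal to $\mc{A}_0^*$. So there is $a \in \mc{A}$ such that $y = x - a$ satisfies $\omega(y^*y) \leq n^{-2}$. Apply Lemma \ref{majorant} to $u = ny^*y$ with $\varepsilon$ small. This gives $g \in \mc{A}$ with
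\begin{equation*}
\re g \geq ny^*y, \qquad \Phi(g) \geq 0, \qquad \omega(g) \leq 2/n.
\end{equation*}
By Lemma \ref{cutoff}, $b = (1+g)^{-1}$ is a contraction in $\mc{A}$ and
\begin{equation}\label{normclose}
\Vert xb - ab \Vert = \Vert yb \Vert \leq \frac{1}{2\sqrt{n}}.
\end{equation}
Also $\Phi(b) = (1 + \Phi(g))^{-1} \geq 1 - \Phi(g)$, so
\begin{equation}\label{nearone}
\omega\big((1-b)^*(1-b)\big) \leq 2\,\omega(1 - \Phi(b)) \leq 4/n.
\end{equation}

The pairs $\iota = (\omega,n)$ form a directed set under the product order. Write $a_\iota$ and $b_\iota$ for the operators just constructed, and let $z$ be an ultraweak cluster point of the bounded net $\{1 - b_\iota\}$. For each $\omega$ as above, \eqref{nearone} and the weak lower semicontinuity of the GNS norm give $\omega(z^*z) = 0$. Thus $\Phi(z^*z) = 0$, and $z = 0$ because $\Phi$ is faithful. It follows that $b_\iota \to 1$ ultraweakly. By \eqref{normclose}, $a_\iota b_\iota \to x$ ultraweakly, and so $x \in \mc{A}$.
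\end{proof}

\begin{remark}
If $\mc{M}$ is $\sigma$-finite, Theorem \ref{maximality} and \cite{JOS} show that $\mc{A}$ is invariant under the modular group of every faithful normal state $\omega$ with $\omega = \omega \circ \Phi$. The hypothesis of Xu's theorem \cite{Xu} is therefore always satisfied.
\end{remark}

\end{document}
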